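# A SPECTRAL DECOMPOSITION THEORY FOR LOGNORMAL CASCADES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find every random measure that can arise as a limit in law when a stationary lognormal cascade on $\mathbb R^d$ acts on independent, stationary, short-range random measures, however these are chosen and normalized. The limits obey a Lévy–Khinchin formula built from subcritical and critical Gaussian multiplicative chaos. No moment is assumed. As a consequence we obtain all stationary solutions of finite range of Mandelbrot's scale-invariance equation. For Hölder covariances this proves the classification conjectured by Duplantier, Rhodes, Sheffield and Vargas.

## 1. History of the fixed-point problem

Kahane's positive $T$-martingales [K2] give a common setting for the random measures obtained by multiplying a fixed measure by more and more random densities. For Mandelbrot's cascades on a tree [M], the limiting total mass solves
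$$Y\overset d=\sum_i W_iY_i, \tag{1.1}$$
where the $Y_i$ are independent copies of $Y$, independent of the weights. Kahane and Peyrière [KP] decided when there is a solution of finite mean. The connection with smoothing processes [HL] led Durrett and Liggett [DL] to find all nonnegative solutions. Besides the cascade mass, there is a critical solution of infinite mean, and there are stable transforms of both. See [BK, ABM, AM] for the definitive versions.

This theory rests on the independence of the $Y_i$. Waymire and Williams [WW] bypassed (1.1) by means of weight systems and size-biasing, and suggested that these tools might in turn bear on the fixed-point problem under dependence. We take up that problem for the following cascades, in which neighboring cells are correlated at every scale.

**Stationary lognormal cascades.** Random measures are Radon measures on $\mathbb R^d$, with the vague topology. A random field or measure has *range* $r$ if its restrictions to any two sets at distance greater than $r$ are independent.

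Fix a real $b>1$. Let $\xi$ be a stationary centered Gaussian field of range $R$, with variance $\sigma^2>0$ and Hölder continuous covariance. For independent copies $\xi_j$ put
$$S_n(x)=\sum_{j<n}\xi_j(b^jx),\qquad \theta=\frac{\sqrt{2d\log b}}{\sigma},\qquad X_n=S_n-\theta\sigma^2n,\qquad Q_n=e^{X_n}.$$
The associated chaos measures are
$$Z_\alpha=\frac1{2(\theta-\alpha)}\lim_n e^{\alpha S_n-\alpha^2\sigma^2n/2}dx\quad(0<\alpha<\theta),\qquad Z_\theta=\lim_n(\theta\sigma^2n-S_n)e^{\theta S_n-\theta^2\sigma^2n/2}dx. \tag{1.2}$$
Up to the constant factor, the first is Kahane's chaos [K1]. The second is the critical chaos of [DRSV]. The counterpart of (1.1) is *Mandelbrot's equation*
$$M\overset d=W\cdot M'(b\,\cdot),\qquad W=e^{\xi+\mu},\ \mu\in\mathbb R. \tag{1.3}$$
Here $M'$ is a copy of $M$ independent of $W$, and $M'(b\,\cdot)$ is the measure $A\mapsto M'(bA)$. When imposed for every $b$, this property is called lognormal $\star$-scale invariance.

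Allez, Rhodes and Vargas [ARV] proved that a $\star$-scale invariant measure with a moment of order greater than one, and with suitable decorrelation, is Kahane's chaos. Log-infinitely divisible multipliers were treated in [RSV]. Three further families of solutions are known, all of infinite mean: critical chaos [DRSV], atomic chaos [BJRV], and frozen chaos [DRSV, MRV]. It was conjectured in [DRSV] that these four families exhaust the nontrivial solutions of finite range. To our knowledge this has remained open.

A broader question is which measures can be limits of the cascade at all. The known answers, such as [MRV, La], concern particular approximations with explicit normalizations. We show that in the stationary short-range setting every limit is a superposition of the four families. The conjecture then follows from (1.3) for a single value of $b$.

## 2. Main results

The analysis of (1.1) goes through a closed equation for a Laplace transform in one variable. There is no such equation for (1.3), and most of its solutions have no first moment. We use instead (i) a weight system built from the unknown measure, (ii) size-biasing along paths that stay below a barrier, and (iii) a representation of the resulting intensities as space-time harmonic functions.

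Realize each $\xi_j$ as the time-one value of a Brownian motion with values in fields. This extends $X_n$ to real times $t\ge0$, so that $X_t(x)$ is a Brownian motion with variance $\sigma^2$ and drift $-\theta\sigma^2$. Let $(\mathcal F_t)$ be the filtration of these fields, and let $I_n=[0,b^{-n})^d$.

**Definition 2.1.** A *cascade system* is a sequence of stationary random measures $M=M_0,M_1,\dots$ such that, for every $n$, $M=Q_nM_n$, and $M_n$ has range $Rb^{-n}$ and is independent of $\mathcal F_n$.

For a cascade system and a level $z$, put
$$u_n(z)=E\,\frac{M_n(I_n)}{e^z+M_n(I_n)},\qquad D_t(x)=z-X_t(x),\qquad B_z=\{x: D_t(x)\ge0\text{ for all }t\}.$$
We write $D_t$ for $D_t(0)$. Each $u_n$ is nonincreasing and tends to $0$ at $+\infty$.

**Theorem 2.1 (A weight system bound).** *There is $C_0=C_0(d,b,R)$ such that, for every cascade system and all $n,z$, with $\rho_j=\min(1,C_0u_j)$,*
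$$b^{dn}E\Big[u_n(D_n)\prod_{j<n}\big(1-\rho_j(D_j)\big)\Big]\le C_0\,u_0(z).$$

**Theorem 2.2 (A barrier bound).** *For every cascade system there is $C$ such that, for all sufficiently large $z$,*
$$E\int_{I_0\cap B_z}\frac{M(dx)}{e^z+M\{x\}}\le C\,u_0(z).$$

These two bounds lead to the classification.

**Theorem 2.3 (Spectral decomposition).** *For a random measure $M$ the following are equivalent.*

(i) *$M$ is the limit in law, along a subsequence, of $Q_nN_n$, where $N_n$ is stationary, has range $Rb^{-n}$, and is independent of $Q_n$.*

(ii) *$M$ has the law of the first term of a cascade system.*

(iii) *There is a finite measure $\Sigma$ on $(0,\min(1,\theta)]$ such that, for all continuous $f\ge0$ of compact support,*
$$E\,e^{-M(f)}=E\exp\Big(-\int\Sigma(d\alpha)\int f(x)^\alpha\,Z_\alpha(dx)\Big). \tag{2.1}$$

*For a cascade system, (2.1) holds conditionally on $\mathcal F_\infty$.*

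**Theorem 2.4 (The solutions of Mandelbrot's equation).** *Let $\xi$ be as above, except that its range need not be finite, and put $m(\alpha)=b^dEW(0)^\alpha$. Equation (1.3) has a nonzero stationary solution of finite range if and only if $\xi$ has finite range and $m(\alpha)=1$ for some $\alpha\in(0,1]$. In that case let $\alpha$ be the smallest root. Then $\alpha\le\theta$, and these solutions are exactly the laws (2.1) with $\Sigma=c\delta_\alpha$, $c>0$. Thus $M$ is*

- *a multiple of Kahane's chaos, if $\alpha=1<\theta$;*
- *a multiple of critical chaos, if $\alpha=1=\theta$;*
- *an $\alpha$-stable random measure directed by Kahane's chaos, if $\alpha<\min(1,\theta)$;*
- *an $\alpha$-stable random measure directed by critical chaos, if $\alpha=\theta<1$.*

*Remark 1.* The diffuse part of (2.1) is $\Sigma\{1\}Z_1$, and the rest of $\Sigma$ produces atoms. Hence, whatever the normalization, the only possible diffuse limits are the multiples of $Z_1$. When $\sigma^2>2d\log b$, every limit is purely atomic. Formula (2.1) is analogous to the superpositions of traveling waves that Hamel and Nadirashvili [HN] constructed for the Fisher–KPP equation.

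*Remark 2.* If $\xi$ has range $R$, it suffices in Theorem 2.4 that $M$ be strongly mixing. By this we mean that $|P(A\cap A')-P(A)P(A')|\to0$ uniformly over events determined by $M$ on two sets whose distance tends to infinity. Indeed, let $f,g$ have supports at distance greater than $R$. Iterate (1.3) $n$ times and condition on the multipliers. This gives $Ee^{-M(f)-M(g)}=Ee^{-M(f)}Ee^{-M(g)}+o(1)$, so $M$ has range $R$.

Ergodicity does not suffice. For $d\ge2$, take isotropic Poisson hyperplanes with marks of intensity $s^{-1-\beta}ds$, $0<\beta<1$. Let $N$ be the sum of their surface measures weighted by the marks, so that $N(b\,\cdot)\overset d=b^{d-1+1/\beta}N$. For small $\sigma$, the mean-one cascade applied to $N$ is a nonzero, diffuse, ergodic solution of (1.3) with $m(1)=b^{1-1/\beta}<1$. The finite-range solutions of the same equation are purely atomic.

*Remark 3.* The weights in Theorem 2.1 follow the idea behind Lyons's capacity estimate [Ly]. Barriers and harmonic functions of killed walks were used for (1.1) in [BK, AM], and conditioning on the multipliers in [ABM]. For smooth covariances, Lemma 2.5(a) below and the construction of $Z_\theta$ are known [DRSV]. We prove both under our hypotheses.

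We turn to the proofs. Say that $D$ is *alive at $t$* if $D_s\ge0$ for $s\le t$. Let $\widehat P$ be the law of driftless Brownian motion with variance $\sigma^2$ started at $z$. The size-biasing formula is
$$b^{dt}E\,F\big((D_s)_{s\le t}\big)=\widehat E\big[e^{\theta(D_t-z)}F\big((D_s)_{s\le t}\big)\big]. \tag{2.2}$$
By reflection, the kernel of this motion killed at $0$ satisfies $q_t(z,y)\le Czy\,t^{-3/2}$.

We also use Campbell's formula repeatedly. Suppose the measures $\Gamma_y$ are jointly stationary, independent of $\mathcal F_t$, and have intensities $c(y)$. Then, given $\mathcal F_t$, the measure $\Gamma_{D_t(x)}(dx)$ has mean $c(D_t(x))\,dx$.

**The weight system bound.** Fix $n$ and put
$$v_k(y)=b^{d(n-k)}E\Big[u_n(D_n)\prod_{k\le j<n}(1-\rho_j(D_j))\,\Big|\,D_k=y\Big].$$
We prove $v_k\le C_0u_k$ by descending induction on $k$. The case $k=n$ is trivial. After a dilation, it suffices to treat $k=0$, assuming the bound for $1\le k\le n$. Define
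$$\mu_{n,y}(dx)=M_n(dx)\;b^{dn}\int_{x-I_n}\frac{dx'}{e^y+M_n(x'+I_n)}. \tag{2.3}$$
This measure has intensity $b^{dn}u_n(y)$. It gives a set $A$ mass at most $b^{dn}|A-I_n|$, even if $y$ is allowed to depend on $x$. On $I_0$ consider
$$Y(dx)=w_n(x)\,\mu_{n,D_n(x)}(dx),\qquad w_k(x)=\prod_{j<k}\big(1-\rho_j(D_j(x))\big).$$
Then $Y\le e^{-z}M$, and
$$E[Y(dx)\mid\mathcal F_k]=b^{dk}w_k(x)v_k(D_k(x))\,dx.$$
In particular $EY(I_0)=v_0(z)$.

Let $\ell=R+2\sqrt d$. Given $\mathcal F_k$, the restrictions of $Y$ to sets at distance greater than $\ell b^{-k}$ are independent. Apply $2aa'\le a^2+a'^2$ and stationarity. For $1\le k\le n$, the pairs with $\ell b^{-k}<|x-x'|\le\ell b^{1-k}$ then contribute to $EY(I_0)^2$ at most
$$Cb^{dk}E[w_k^2v_k(D_k)^2]=Cb^{dn}E\big[w_nu_n(D_n)\cdot w_kv_k(D_k)\big].$$
For $k<n$ we have $v_k\le\rho_k$. Indeed $v_k$ vanishes where $\rho_k=1$, and elsewhere $v_k\le C_0u_k=\rho_k$. Also $v_n\le1$. The sum over $k$ therefore telescopes:
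$$\sum_{k=1}^nw_kv_k(D_k)\le\sum_{k<n}w_k\rho_k(D_k)+w_n=1.$$
The pairs with $|x-x'|\le\ell b^{-n}$ contribute at most $Cv_0(z)$, by the mass bound following (2.3).

Thus $EY(I_0)^2\le C_1v_0(z)$, with $C_1$ depending only on $d,b,R$. By Cauchy–Schwarz,
$$u_0(z)\ge E\frac{Y(I_0)}{1+Y(I_0)}\ge\frac{v_0(z)^2}{v_0(z)+C_1v_0(z)}.$$
The choice $C_0=1+C_1$ closes the induction. ∎

**Uniform estimates on the field.** To remove the weights we need information on all points at once. Put
$$\operatorname{osc}_n(x)=\sup\{|X_n(x')-X_n(x)|:|x'-x|\le\sqrt d\,b^{-n}\}.$$

**Lemma 2.5.** *There is a constant $K$ such that, for every bounded set $J$ and every $z>0$, the following hold almost surely.*

(a) *$\sup_{x\in J}X_t(x)\to-\infty$ as $t\to\infty$.*

(b) *For all large $N$ and every $x\in J\cap B_z$, at least half of the integers $n\in[N,2N)$ satisfy both $D_n(x)\ge n^{1/4}$ and $\operatorname{osc}_n(x)\le K$.*

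*Proof.* Fix a small $\kappa>0$. Let $L_j(x)$ be the $\kappa$-Hölder seminorm of the $j$th field on the ball of radius $2\sqrt d$ about $b^jx$, maximized over its time parameter. These variables are independent in $j$ and have Gaussian tails. If $|x-x'|\le\sqrt d\,b^{-n}$ and $t\le i\le n$, with $i$ an integer, then
$$|X_t(x)-X_t(x')|\le C\sum_{j<i}L_j(x)\,b^{-\kappa(n-j)}. \tag{2.4}$$
An *$n$-cell* is a cube of the grid $b^{-n}\mathbb Z^d$ meeting $J$. There are $O(b^{dn})$ of them. Put $k=k(n)=\lceil\log^2n\rceil$. By a union bound, almost surely for large $n$ we have $L_j\le n$ on all $n$-cells for all $j\le n$. Hence, for large $n$,
$$X_t\text{ varies by at most }1\text{ on each }n\text{-cell, for }t\le n-k. \tag{2.5}$$

(a) Take an $n$-cell with corner $x_0$. For $1\le i\le n$, let $V_i$ be the supremum of $X_t(x)-X_{n-i}(x)$ over $x$ in the cell and $t\in[n-1,n]$. It is independent of $\mathcal F_{n-i}$. By (2.4), a level $j\le n-2$ contributes to $Ee^{\theta V_i}$ a factor at most $b^{-d}(1+Cb^{-\kappa(n-j)})$. The last level contributes a constant. So
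$$Ee^{\theta V_i}\le Cb^{-di},\qquad Ee^{2\theta V_i}\le C^i.$$
Take $i=n$ and apply Borel–Cantelli. For large $n$ we get $X_t\le k$ on all $n$-cells for all $t\le n$.

Fix $A>0$. If $V_n\ge-A$ and $n$ is large, then $X_t(x_0)\le k$ for $t\le n-k$, and $X_{n-k}(x_0)+V_k\ge-A-1$ by (2.5). On this event we bound $1$ by $e^{\theta(A+1+X_{n-k}(x_0)+V_k)}$, and distinguish two cases.

- If $V_k\le k^2$, then $X_{n-k}(x_0)\ge-k^2-A-1$. By (2.2) and the bound on $q_t$, the expected number of such cells is $O(k^5n^{-3/2})$.
- If $V_k>k^2$, the expected number is $O(b^{dk}C^ke^{-\theta k^2})$.

Both bounds are summable in $n$. Since $A$ is arbitrary, (a) follows.

(b) Suppose $x\in J\cap B_z$ has $D_n(x)<n^{1/4}$ for more than $N/4$ integers in $[N,2N)$, and let $n$ be the last of them. Let $x_0$ be the corner of the $(n+k(3N))$-cell containing $x$. By (2.5), $D_t(x_0)\ge-1$ for $t\le n$. Moreover $D_j(x_0)\le H:=2N^{1/4}+1$ at more than $N/4$ integer times $j\le n$, including $j=n$.

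Under $\widehat P$, a visit below $H$ is followed within time $H^2$ by a passage below $-1$ with probability bounded below. So this event has $\widehat P$-probability at most $Ce^{-c\sqrt N}$. By (2.2), the expected number of such cells, summed over $n$, is at most $CNb^{dk(3N)}e^{\theta H-c\sqrt N}$. This is summable in $N$.

Finally, (2.4) gives $\sum_{n<2N}\operatorname{osc}_n(x)\le C\sum_{j<2N}L_j(x)$. Apply the exponential Chebyshev inequality on each $2N$-cell, with slightly larger balls in the definition of $L_j$. For large $N$ the sum is at most $C'N$ throughout $J$. With $K=4C'$, at most $N/4$ of its terms exceed $K$. ∎

**The barrier bound.** *Step 1: the weights are close to one above a curve.* Put $y(t)=z_0+(1+t)^{1/16}$. We claim that, if $z_0$ is large,
$$\rho_n(y(n))\le\tfrac14(n+1)^{-2}\quad\text{for all }n. \tag{2.6}$$
Assume this for the indices $j<n$. Start $D$ at $z=y(0)+1$, and consider the event that $D_j\ge y(j)$ for $j<n$ and $y(n)-1\le D_n\le y(n)$. On this event $w_n\ge1/2$.

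If $y(\cdot)$ were constant, the event would have $\widehat P$-probability at least $cn^{-3/2}$, by reflection. Since $\int_0^\infty y'(t)^2dt<\infty$, the Cameron–Martin formula and Cauchy–Schwarz show that its actual probability is at least $cn^{-3}$. Theorem 2.1 and (2.2) now give
$$u_n(y(n))\le Cn^3e^{-\theta n^{1/16}},$$
with $C$ independent of $z_0$. This proves (2.6) at $n$ whenever $n\ge n_0$, for some $n_0$ independent of $z_0$. Choosing $z_0$ large takes care of $n<n_0$.

*Step 2: removal of the weights.* Condition $D$, started at $z$, to be alive at $n$ and to end at $y\ge n^{1/4}$. It becomes a three-dimensional Bessel bridge. Such bridges are stochastically increasing in both endpoints. If one endpoint is $0$, the bridge is the modulus of a Brownian bridge in $\mathbb R^3$.

For $1\le j\le n/2$, compare with the bridge from $z$ to $0$. The probability that $D_j<y(j)$ is at most $Cy(j)^3j^{-3/2}$, which is summable. For fixed $j$ it tends to $0$ as $z\to\infty$, uniformly in $n$.

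For $n/2<j<n$, compare with the bridge from $0$ to $y$. For large $n$ the corresponding probabilities have sum at most
$$Cy(n)^3\sum_{i\ge1}i^{-3/2}e^{-c\sqrt n/i}=O(n^{3/16-1/4}).$$
So for large $z$ and $n$, the bridge satisfies $D_j\ge y(j)$ for all $j<n$ with probability at least $1/2$. In that case $w_n\ge1/2$ by (2.6). Theorem 2.1 yields
$$b^{dn}E\big[u_n(D_n);\ \text{alive at }n,\ D_n\ge n^{1/4}\big]\le4C_0u_0(z). \tag{2.7}$$

*Step 3: passage to the limit.* Let $Y_n$ be the measure $\mu_{n,D_n(x)}(dx)$, restricted to those $x\in I_0$ that are alive at $n$ and have $D_n(x)\ge n^{1/4}$. Its expected mass is the left side of (2.7).

Let $x\in B_z\cap I_0$, and let $n$ satisfy the two conditions in Lemma 2.5(b). By (2.3), the density of $Y_n$ with respect to $M$ at $x$ is at least
$$\big(e^z+e^KM\{x':|x'-x|\le\sqrt d\,b^{-n}\}\big)^{-1}.$$
Hence the density of $N^{-1}\sum_{N\le n<2N}Y_n$ has lower limit at least $\frac12(e^z+e^KM\{x\})^{-1}$ on $B_z\cap I_0$. Fatou's lemma proves Theorem 2.2. ∎

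**The chaos measures.** For $\alpha\le\theta$ write $\lambda=\theta-\alpha$ and
$$h_\alpha(t,y)=e^{-\theta y}\,\frac{\sinh\lambda y}{\lambda}\,e^{-\lambda^2\sigma^2t/2},$$
where the fraction means $y$ if $\lambda=0$. By (2.2),
$$Z^z_{\alpha,t}(dx)=b^{dt}h_\alpha(t,D_t(x))\,\mathbf 1\{x\text{ alive at }t\}\,dx$$
is a measure-valued martingale with intensity $h_\alpha(0,z)$.

Let $0<\alpha\le\theta$. Split pairs of points by their distance, as in the proof of Theorem 2.1. The expected $Z^z_{\alpha,n}\otimes Z^z_{\alpha,n}$-measure of the pairs in a bounded set at distance at most $Rb^{-i}$, $i\le n$, is at most
$$C\sum_{k\ge i}b^{dk}E[h_\alpha(k,D_k)^2;\ \text{alive at }k].$$
This series converges. If $\lambda=0$, its terms are $O(k^{-3/2})$. If $0<\lambda<\theta$, they are $O(e^{-\lambda^2\sigma^2k/2})$, because $e^{-\theta y}\sinh^2\lambda y\le e^{\lambda y}$ for $y\ge0$. So the martingale converges almost surely and in $L^2$ on test functions. Its limit $Z^z_\alpha$ has no atoms.

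Let $J$ be bounded and open. By Lemma 2.5(a), the events $\{J\subset B_z\}$ increase to an event of probability one. The same lemma shows that
$$h_\alpha(t,z-X_t)/h_\alpha(t,-X_t)\to e^{-\alpha z}$$
uniformly on $J$. Therefore $b^{dn}h_\alpha(n,-X_n)\,dx$ converges. Its limit is the measure $Z_\alpha$ of (1.2), which is thus nonzero and diffuse, and
$$Z_\alpha^z=e^{-\alpha z}Z_\alpha\quad\text{on }J,\text{ when }J\subset B_z. \tag{2.8}$$
The same comparison shows that $Q_n^{-\alpha}Z_\alpha$ is a local function of the fields of index $j\ge n$, and that
$$Q_n^{-\alpha}Z_\alpha=e^{-\lambda^2\sigma^2n/2}\,Z_\alpha^{(n)}(b^n\cdot), \tag{2.9}$$
where $Z_\alpha^{(n)}$ is the copy of $Z_\alpha$ built from those fields.

**The spectral measure of a cascade system.** We use the following theorem of Widder [Wi], in its form for $\mathbb R^3$ [LZ]. A nonnegative solution of $\partial_tF+\frac{\sigma^2}2\Delta F=0$ on $(0,\infty)\times\mathbb R^3$ has the form
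$$F(t,x)=\int e^{\zeta\cdot x-\sigma^2|\zeta|^2t/2}\,\nu(d\zeta)$$
for a unique measure $\nu$.

Put $M_t=e^{-X_t}M$ for real $t$. This measure and the increments of the field after $t$ are jointly stationary and independent of $\mathcal F_t$. Call a Borel function $\phi\ge0$ on $[0,\infty)$ *admissible* if $(1+s)\phi(s)$ is bounded. For $z>0$ define
$$\Gamma^\phi_{t,z}(dx)=\mathbf 1\{X_{t'}(x)-X_t(x)\le z\text{ for all }t'\ge t\}\;\phi(e^{-z}M_t\{x\})\,e^{-z}M_t(dx).$$
Let $b^{dt}g^\phi_t(z)$ be its intensity. By Theorem 2.2, $g_0^\phi(z)$ is finite for large $z$ and tends to $0$ as $z\to\infty$. Moreover
$$\Gamma^\phi_{0,z}(dx)=\mathbf 1\{x\text{ alive at }t\}\,\Gamma^\phi_{t,D_t(x)}(dx), \tag{2.10}$$
and the same identity holds between any two times.

Take intensities and use (2.2). The functions $G_t(z)=e^{\theta z}g_t^\phi(z)$ satisfy
$$G_s(z)=\int_0^\infty q_{t-s}(z,y)G_t(y)\,dy\qquad(s<t).$$
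Equivalently, $G_t(|x|)/|x|$ is space-time harmonic for Brownian motion in $\mathbb R^3$. It is finite at some point at time $0$, so it is finite and smooth for $t>0$. Widder's theorem and an average over rotations give
$$g_t^\phi(z)=\int h_\alpha(t,z)\,\pi_\phi(d\alpha)\qquad(t\ge0). \tag{2.11}$$
By uniqueness of Laplace transforms, $g_0^\phi$ determines $\pi_\phi$. This measure is finite, since $h_\alpha(0,z)\ge ze^{-\theta z}$. It is carried by $(0,\theta]$, since $g_0^\phi(z)\to0$.

Uniqueness also shows that $\pi_\phi$ is countably additive in $\phi$. Hence there is a measure $\pi$ on $(0,\theta]\times[0,\infty)$ with
$$\pi_\phi(d\alpha)=\int\phi(s)\,\pi(d\alpha,ds),\qquad\iint\frac{\pi(d\alpha,ds)}{1+s}<\infty. \tag{2.12}$$

Next we move the barrier. For $a>0$ put $\phi_a(s)=e^a\phi(e^as)$. Restrict $\Gamma^{\phi_a}_{0,z+a}$ to the points that are alive at $T$ for the barrier $z$. As $T\to\infty$, these measures decrease to $\Gamma^\phi_{0,z}$. Their intensity is
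$$b^{dT}E\big[g_T^{\phi_a}(D_T+a);\ \text{alive at }T\big].$$
Insert (2.11), apply (2.2), and use the identity
$$\sinh\lambda(y+a)=e^{\lambda a}\sinh\lambda y+e^{-\lambda y}\sinh\lambda a.$$
The intensity becomes
$$\int e^{-\alpha a}h_\alpha(0,z)\,\pi_{\phi_a}(d\alpha)+O\big(\widehat P(\text{alive at }T)\big).$$
The error tends to zero. By uniqueness,
$$\pi_{\phi_a}(d\alpha)=e^{\alpha a}\pi_\phi(d\alpha). \tag{2.13}$$
Replacing $\phi$ by $\phi_{-a}$ extends this to all real $a$.

On $\{s=0\}$, equation (2.13) forces $\alpha=1$. On $\{s>0\}$, it says that $s^{\alpha-1}\pi(d\alpha,ds)$ is invariant under dilations of $s$. Therefore
$$\pi(d\alpha,ds)=c\,\delta_1(d\alpha)\delta_0(ds)+\Pi(d\alpha)\,s^{-\alpha}ds, \tag{2.14}$$
where $c=0$ if $\theta<1$. The integrability in (2.12) shows that $\Pi$ is carried by $\alpha<1$, and that $\int\Pi(d\alpha)/(\alpha(1-\alpha))<\infty$.

**A necessary condition for a limit.** Assume (i) of Theorem 2.3. For fixed $k$, the measures $(Q_n/Q_k)N_n$ are tight along the subsequence, because $Q_k$ is positive and continuous. They are stationary and have range $Rb^{-k}$. A diagonal argument gives limits in law $M_k$ with these properties, and with
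$$M_k\overset d=(Q_{k+1}/Q_k)M_{k+1}$$
for independent factors. Kolmogorov's extension theorem realizes them as a cascade system. This proves (ii).

Now take a cascade system. By (2.10) and (2.11),
$$E[\Gamma^\phi_{0,z}\mid\mathcal F_t]=\int Z^z_{\alpha,t}\,\pi_\phi(d\alpha).$$
Both sides converge in $L^1$ on test functions, the right side by dominated convergence in $\alpha$. With (2.8), we obtain on $J$, when $J\subset B_z$,
$$E[\Gamma^\phi_{0,z}\mid\mathcal F_\infty]=\int e^{-\alpha z}Z_\alpha\,\pi_\phi(d\alpha).$$
Insert (2.14) and let $z\to\infty$. Given $\mathcal F_\infty$, the diffuse part of $M$ has mean $cZ_1$. The point process of the locations $x$ and masses $s$ of the atoms of $M$ has intensity
$$\int\Pi(d\alpha)\,Z_\alpha(dx)\,s^{-1-\alpha}ds. \tag{2.15}$$
This intensity is diffuse in $x$. So the conditional law of $M$ has no fixed atoms.

If $f$ and $g$ have disjoint compact supports, then for all large $n$,
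$$E[e^{-M(f)-M(g)}\mid\mathcal F_n]=E[e^{-M(f)}\mid\mathcal F_n]\;E[e^{-M(g)}\mid\mathcal F_n].$$
Let $n\to\infty$, for a countable determining family of such pairs, and approximate Borel sets from inside by compact sets. It follows that, given $\mathcal F_\infty$, the restrictions of $M$ to disjoint Borel sets are independent.

By Kingman's theorem [Ki], a random measure with this independence property and no fixed atoms is the sum of a deterministic diffuse measure and a Poisson family of atoms. The diffuse measure is therefore $cZ_1$, and the Poisson intensity is (2.15). Since
$$\int_0^\infty(1-e^{-sf})s^{-1-\alpha}ds=\frac{\Gamma(1-\alpha)}{\alpha}f^\alpha,$$
we obtain (2.1), conditionally on $\mathcal F_\infty$, with the finite measure
$$\Sigma=c\,\delta_1+\frac{\Gamma(1-\alpha)}{\alpha}\,\Pi.$$

**A sufficient condition for a limit.** Let $\Sigma$ be as in (iii). By (2.8),
$$E[Z_\alpha(J);\,J\subset B_z]\le e^{\alpha z}h_\alpha(0,z)|J|\le z|J|.$$
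Hence $\int Z_\alpha(J)\,\Sigma(d\alpha)<\infty$ almost surely. The Poisson construction just described then defines a Radon measure $M$ satisfying (2.1) conditionally on $\mathcal F_\infty$.

The conditional law of $M_n=Q_n^{-1}M$ is given by the same formula, with $Q_n^{-\alpha}Z_\alpha$ in place of $Z_\alpha$. By (2.9), $M_n$ is stationary, has range $Rb^{-n}$, and is independent of $\mathcal F_n$. This proves (ii), and (i) follows with $N_n=M_n$. Theorem 2.3 is proved. ∎

**The fixed points.** Let $M$ be a nonzero stationary solution of (1.3) with range $R$. We first show that $\xi$ has range $R$.

Iterate (1.3) $n$ times. Since $\sup_{I_0}W^{-1}$ is integrable, a union bound over cells shows that the product of the multipliers exceeds $e^{-Cn}$ throughout $I_0$ with probability at least $1/2$. For large $n$, the cube $I_0$ contains $cb^{dn}$ cells at mutual distance greater than $Rb^{-n}$. Choose $A$ with $P(M(I_0)\ge A)\le1/4$. Then
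$$\tfrac14\ge\tfrac12\Big(1-\big(1-P(M(I_0)\ge Ae^{Cn})\big)^{cb^{dn}}\Big).$$
So $P(M(I_0)\ge Ae^{Cn})=O(b^{-dn})$, and $M(I_0)$ has a finite moment of some order $2s>0$.

Let $|x-x'|>R$. Let $U,U'$ be the balls of radius $r$ about these points, and put $e_r=EM(bU)^s\in(0,\infty)$. As $r\to0$, equation (1.3) and the continuity of $W$ give
$$E[M(U)^sM(U')^s]\sim E[W(x)^sW(x')^s]\,e_r^2,\qquad EM(U)^s\sim EW(0)^s\,e_r.$$
Since $M(U)$ and $M(U')$ are independent, $W(x)^s$ and $W(x')^s$ are uncorrelated. Hence the covariance of $\xi$ vanishes beyond distance $R$.

Now put $a=\mu+\theta\sigma^2$, so that $W=e^aQ_1$ and
$$m(\alpha)=e^{\alpha a+\lambda^2\sigma^2/2}.$$
By (1.3), the laws of $e^{an}M(b^n\cdot)$ are those of a cascade system. For this system $g_1^\phi=g_0^{\phi_a}$. By (2.11) and (2.13),
$$e^{-\lambda^2\sigma^2/2}\,\pi_\phi=e^{\alpha a}\,\pi_\phi.$$
Thus $\Sigma$ is carried by the roots of $m(\alpha)=1$ in $(0,\min(1,\theta)]$. The quadratic $\log m$ has product of roots $\theta^2$. So only its smaller positive root can occur, and that root is at most $\theta$ whenever it exists. Since $M\ne0$, it exists, it is at most $1$, and $\Sigma=c\delta_\alpha$ with $c>0$.

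Conversely, suppose $\xi$ has finite range and $\alpha\le1$ is the smaller root. Then (2.9) reads $Z_\alpha=W^\alpha\,Z_\alpha^{(1)}(b\,\cdot)$. By (2.1), the measure with $\Sigma=c\delta_\alpha$ solves (1.3). It is nonzero, stationary and of finite range. This proves Theorem 2.4. ∎
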